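\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[K-stability of weighted complete intersections]{K-stability of smooth Fano weighted complete intersections of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

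\begin{abstract}
We prove that the stability threshold of a smooth well formed Fano weighted complete intersection of dimension $n\ge 6$ and index $r$ exceeds $\frac{n+1}{300r}$, whatever its codimension, weights, degrees and equations. Thus all such varieties of index at most $\frac{n+1}{300}$ are K-stable and admit K\"ahler--Einstein metrics. In particular, for each value of the index only finitely many families can have a smooth member that is not K-stable.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Weighted complete intersections are one of the main sources of smooth Fano varieties of Picard rank $1$. The bounds of V.\,Przyjalkowski and C.\,Shramov~\cite{PS20} make it possible to list their families in any given dimension. The next step in the classification is to construct moduli spaces for these families, and for this one wants to know that their members are K-stable. By~\cite{CDS15} and~\cite{Ti15}, K-stability also provides K\"ahler--Einstein metrics.

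A folklore conjecture predicts that all smooth Fano complete intersections in projective spaces, apart from linear spaces and quadrics, are K-stable; see~\cite[\S1]{CDG26}. It is natural to expect the same in the weighted case. K.\,Fujita~\cite{Fu19} proved K-stability for hypersurfaces of index $1$. H.\,Abban and Z.\,Zhuang proved it for hypersurfaces of index $2$, and for hypersurfaces of index $r\ge 3$ and dimension at least $r^3$; see~\cite{AZ22} and~\cite{AZ23}. Weighted hypersurfaces of index $1$ and $2$ are treated in~\cite{CFST26}. In higher codimension, known cases include intersections of two quadrics~\cite{AGP06}, divisors of index $1$ in quadrics~\cite{Hu26}, and complete intersections of index $1$ whose dimension is at least ten times their codimension~\cite{Zh20}. K-polystability of a \emph{general} member is proved in~\cite{CDG26} for all families of usual Fano complete intersections and for a class of weighted ones.

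We are concerned with \emph{all} smooth members of a family. We allow the index to grow linearly with the dimension, and impose no conditions on the codimension or on the weights. Recall that a Fano variety $X$ is K-stable if its stability threshold $\delta(X)$ is greater than $1$; see~\cite{FO18} and~\cite{BJ20}. Our main result is as follows.

\begin{theorem}
\label{theorem:main}
Let $X$ be a smooth well formed Fano weighted complete intersection of dimension $n\ge 6$ and index $r$. Then
$$
\delta(X)>\frac{n+1}{300\,r}.
$$
In particular, if $r\le\frac{n+1}{300}$, then $X$ is K-stable and admits a K\"ahler--Einstein metric.
\end{theorem}

The estimate is optimal up to a constant factor, since a divisor in $|\OO_X(1)|$ gives $\delta(X)\le\frac{n+1}{r}$. We did not try to optimize the constant; a finer bound is given in Theorem~\ref{theorem:explicit}. Our method does not settle the conjecture for varieties of large index.

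By a \emph{family} we mean an unordered collection of weights together with an unordered collection of degrees, no weight being equal to a degree, that are realized by a smooth well formed Fano weighted complete intersection. We call a family \emph{K-stable} if all its smooth well formed members are K-stable. We call it \emph{free} if $|\OO_X(1)|$ has no base points for its general member $X$.

\begin{corollary}
\label{corollary:families}
The following assertions hold.
\begin{itemize}
\item[(i)] For every $r$, all but finitely many families of index $r$ (in all dimensions together) are K-stable.
\item[(ii)] The proportion of K-stable families among the free families of dimension $n$ tends to $1$ as $n\to\infty$.
\item[(iii)] The proportion of K-stable families among all families of dimension $n$ has upper limit $1$.
\end{itemize}
\end{corollary}

The proof of Theorem~\ref{theorem:main} has two steps. First we bound the stability threshold along subvarieties of codimension less than $\frac n2$. The usual tool for such subvarieties is a multiplicity bound in the spirit of A.\,Pukhlikov~\cite{Pu02}, whose range of validity shrinks as the codimension of $X$ grows. We replace it by subadjunction and a vanishing theorem for twisted differential forms, which do not depend on the codimension. Then we pass to arbitrary centers using multiplier ideals. This step follows the strategy of T.\,de Fernex, L.\,Ein and M.\,Musta\c{t}\u{a}~\cite{dFEM03} and of Z.\,Zhuang~\cite{Zh20}. However, $|\OO_X(1)|$ may have a large base locus, so that general linear sections through a given point are not available. We bound the degrees of generators of a multiplier ideal instead.

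The paper is organized as follows. In~\S\ref{section:preliminaries} we collect the facts we need about weighted complete intersections and stability thresholds. In~\S\ref{section:small} we deal with centers of small codimension. In~\S\ref{section:bound} we prove Theorem~\ref{theorem:main}, and in~\S\ref{section:families} we deduce Corollary~\ref{corollary:families}. Appendix~\ref{section:weights} contains the elementary inequalities for weights and degrees used in~\S\ref{section:bound} and~\S\ref{section:families}.

\medskip

\textbf{Notation and conventions.}
We work over $\CC$. Varieties and subvarieties are irreducible. Throughout, $X\subset\PP=\PP(a_0,\ldots,a_N)$ is a smooth well formed weighted complete intersection of dimension $n=N-c\ge 2$, given by equations $f_1,\ldots,f_c$ of degrees $d_1,\ldots,d_c$. We put $L=\OO_X(1)$ and
$$
r=\sum a_i-\sum d_j,\qquad \sigma=\sum(a_i-1),\qquad \Pi=d_1\cdot\ldots\cdot d_c.
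$$

\section{Preliminaries}
\label{section:preliminaries}

The variety $X$ is quasi-smooth and does not meet the singular locus of $\PP$; see~\cite[Proposition~2.11 and Corollary~2.14]{PS20}. In other words, the punctured affine cone over $X$ is smooth, and $\CC^*$ acts on it freely. Conversely, a weighted complete intersection of positive dimension with these two properties is smooth and well formed. The sheaf $L$ is an ample line bundle, and $K_X\sim-rL$. One has
\begin{equation}
\label{eq:ring}
\bigoplus_\ell H^0\big(X,\OO_X(\ell)\big)=\CC[x_0,\ldots,x_N]/(f_1,\ldots,f_c),
\end{equation}
and $H^i(X,\OO_X(\ell))=0$ for $0<i<n$ and all $\ell$; see~\cite[\S3.4]{Do82}. If $n\ge 3$, the ring~\eqref{eq:ring} is factorial by~\cite[Exp.~XI, Corollaire~3.14]{SGA2}, so that $L$ generates the Picard group of $X$. If moreover $X$ is Fano, then $r$ is its index.

The cotangent bundle of the punctured cone descends to a vector bundle $\EE$ on $X$. It contains $\Omega_X^1$ as a subbundle and fits into an exact sequence
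\begin{equation}
\label{eq:conormal}
0\longrightarrow\bigoplus_{j=1}^c\OO_X(-d_j)\longrightarrow\bigoplus_{i=0}^N\OO_X(-a_i)\longrightarrow\EE\longrightarrow 0.
\end{equation}

\begin{remark}
\label{remark:linear}
If some $f_j$ has a \emph{linear term}, that is, contains a monomial $x_i$, we can eliminate $x_i$ together with $f_j$. This changes neither the graded ring~\eqref{eq:ring} nor the number $r$. Hence one may always assume that the equations have no linear terms.
\end{remark}

Let $E$ be a prime divisor over $X$, and let $A(E)$ be its log discrepancy. An \emph{$m$-basis type divisor} is a $\QQ$-divisor
$$
D=\frac{1}{mh}\big(\{s_1=0\}+\ldots+\{s_h=0\}\big)\sim_\QQ L,
$$
where $s_1,\ldots,s_h$ is a basis of $H^0(X,\OO_X(m))$. Let $S_m(E)$ be the maximum of $\ord_E D$ over all such divisors. It is attained for every basis compatible with the filtration defined by $\ord_E$.

\begin{theorem}[{see \cite[Corollary~3.6]{BJ20}}]
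\label{theorem:BJ}
The limit $S(E)=\lim S_m(E)$ exists. For every $\varepsilon>0$ there is $m_0$ such that $S_m(E)\le(1+\varepsilon)S(E)$ for all $m\ge m_0$ and all $E$.
\end{theorem}

If $E\subset X$ is a prime divisor in $|bL|$, then
\begin{equation}
\label{eq:S-divisor}
S(E)=\int_0^{1/b}(1-bt)^n\,dt=\frac{1}{b(n+1)}.
\end{equation}
Put $\delta(X,L)=\inf_E\frac{A(E)}{S(E)}$. For a subvariety $Z\subsetneq X$, let $\delta_Z(X,L)$ be the same infimum taken over the divisors whose center on $X$ contains $Z$. If $X$ is Fano, then $\delta(X)=\frac1r\delta(X,L)$; see~\cite[Theorem~4.4]{BJ20}.

The next lemma is a special case of the method of~\cite{AZ22}. We include the short proof.

\begin{lemma}
\label{lemma:AZ}
Let $H\in|bL|$ be a smooth prime divisor, and let $Z\subsetneq H$ be a subvariety. Then
$$
\delta_Z(X,L)\ge\min\left\{b(n+1),\ \frac{n+1}{n}\,\delta_Z(H,L|_H)\right\}.
$$
\end{lemma}

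\begin{proof}
Let $t>0$ be less than the right hand side, and let $E$ be a divisor whose center contains $Z$. Any two filtrations of a vector space admit a common compatible basis. Thus there is an $m$-basis type divisor
$$
D=S_m(H)H+D'
$$
with $\ord_ED=S_m(E)$ and $H\not\subset\operatorname{Supp}D'$. The restriction maps from $H^0(X,\OO_X(\ell))$ to $H^0(H,\OO_H(\ell))$ are surjective. Hence $D'|_H=\sum c_\ell D_\ell$, where $\ell$ runs over the positive integers $m,m-b,m-2b,\ldots$, each $D_\ell$ is an $\ell$-basis type divisor on $H$, and
$$
c_\ell=\frac{\ell\cdot h^0(H,\OO_H(\ell))}{m\cdot h^0(X,\OO_X(m))}.
$$
As $m\to\infty$, the sum $\sum c_\ell=1-bS_m(H)$ tends to $\frac{n}{n+1}$. For each fixed $\ell$ the coefficient $c_\ell$ tends to $0$, while the log canonical threshold of $D_\ell$ is bounded away from $0$. Applying Theorem~\ref{theorem:BJ} to $H$, we see that for $m\gg0$ the pair $(H,tD'|_H)$ is log canonical at the generic point of $Z$. By inversion of adjunction, so is $(X,H+tD')$. Since $tS_m(H)<1$ for $m\gg0$, the same holds for $(X,tD)$. Therefore $A(E)\ge tS_m(E)$, and it remains to pass to the limit.
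\end{proof}

We will use Kawamata's subadjunction~\cite{Ka98} in the following form.

\begin{theorem}[{see \cite[Theorem~1.1]{FH23}}]
\label{theorem:subadjunction}
Let $D$ be an effective $\QQ$-divisor on $X$, and let $Z$ be a log canonical center of $(X,D)$; that is, the pair is log canonical at the generic point of $Z$, and $Z$ is the center of a divisor with log discrepancy $0$. Let $\nu\colon W\to Z$ be the normalization. Then for every rational $\varepsilon>0$ there is an effective Weil $\QQ$-divisor $\Delta$ on $W$ such that
$$
\nu^*(K_X+D+\varepsilon L)\sim_\QQ K_W+\Delta.
$$
\end{theorem}

In~\cite{FH23} the difference $\nu^*(K_X+D)-K_W$ is written as the sum of an effective divisor and the push-forward of a nef divisor from a birational model of $W$. The latter becomes big after adding the pull-back of $\varepsilon L$, which gives the above statement.

\section{Small codimension}
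\label{section:small}

In this section $X$ is not assumed to be Fano. We start with a vanishing result. Its proof is the argument commonly used to check stability of bundles with a two-term resolution, cf.~\cite{BS92}.

\begin{lemma}
\label{lemma:vanishing}
Let $Y$ be a smooth projective variety, and let $\varphi\colon Y\to X$ be a morphism that is generically finite onto its image. Let $1\le k<\dim Y$, and let $M$ be a line bundle on $Y$ numerically equivalent to $s\varphi^*L$ for some rational number $s<k$. Then
$$
H^0(Y,\varphi^*\Omega_X^k\otimes M)=0.
$$
\end{lemma}

\begin{proof}
Write~\eqref{eq:conormal} as $0\to\FF_1\to\FF_0\to\EE\to0$. It induces an exact sequence of vector bundles
$$
0\to\mathcal{C}_k\to\ldots\to\mathcal{C}_1\to\mathcal{C}_0\to\Lambda^k\EE\to0,
\qquad
\mathcal{C}_i=\operatorname{Sym}^i\FF_1\otimes\Lambda^{k-i}\FF_0.
$$
Each $\mathcal{C}_i$ is a direct sum of line bundles $\OO_X(-b)$ with $b\ge k$. So $\varphi^*\mathcal{C}_i\otimes M$ is a direct sum of duals of nef and big line bundles. Since $i\le k<\dim Y$, the Kawamata--Viehweg vanishing theorem gives
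$$
H^i(Y,\varphi^*\mathcal{C}_i\otimes M)=0,\qquad 0\le i\le k.
$$
It follows that $\varphi^*\Lambda^k\EE\otimes M$ has no non-zero sections, and neither does its subbundle $\varphi^*\Omega_X^k\otimes M$.
\end{proof}

\begin{lemma}
\label{lemma:center}
Let $D\sim_\QQ tL$ be an effective $\QQ$-divisor. Suppose that $(X,D)$ has a log canonical center $Z$ of codimension $k<\frac n2$. Then $t\ge k$.
\end{lemma}

\begin{proof}
Suppose that $t<k$, and pick a rational number $s$ with $t<s<k$. Let $\nu\colon W\to Z$ be the normalization, and let $W^o$ be the smooth locus of $W$. Consider the line bundle
$$
G=\nu^*\omega_X\otimes\omega_{W^o}^{-1}
$$
on $W^o$. Restriction of forms gives a non-zero map $\nu^*\Omega_X^{n-k}\to\omega_{W^o}$. Dualizing it and using the isomorphism $\Omega_X^k\cong(\Omega_X^{n-k})^\vee\otimes\omega_X$, we get a non-zero map
\begin{equation}
\label{eq:G}
G\longrightarrow\nu^*\Omega_X^k|_{W^o}.
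\end{equation}
By Theorem~\ref{theorem:subadjunction} with $\varepsilon=s-t$, there are a positive integer $p$ such that $ps$ is an integer, and a non-zero section $u$ of $G^{\otimes p}\otimes\nu^*L^{\otimes ps}$ over $W^o$.

Choose a normal variety $W'$ and a finite surjective morphism $g\colon W'\to W$ such that $g^*\nu^*L\cong B^{\otimes p}$ for a line bundle $B$; see~\cite[Theorem~4.1.10]{La04}. Then $g^*u$ is a section of the $p$-th power of $g^*G\otimes B^{\otimes ps}$. After replacing $W'$ by its normalization in a finite extension of its function field, we may assume that $g^*u$ is the $p$-th power of a rational section of $g^*G\otimes B^{\otimes ps}$. By normality this section is regular on $g^{-1}(W^o)$. Composing it with~\eqref{eq:G}, we obtain a non-zero section of the vector bundle
$$
g^*\nu^*\Omega_X^k\otimes B^{\otimes ps}
$$
over $g^{-1}(W^o)$. The complement of this open set has codimension at least $2$, so the section extends to $W'$. Since $\dim W'=n-k>k$, its pull-back to a resolution of singularities of $W'$ contradicts Lemma~\ref{lemma:vanishing}.
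\end{proof}

Lemma~\ref{lemma:center} is strongest when $k$ is close to $\frac n2$. For basis type divisors one can always reduce to this case.

\begin{proposition}
\label{proposition:small}
Let $Z\subset X$ be a subvariety of codimension $k$, where $1\le k<\frac n2$. Then
$$
\delta_Z(X,L)\ge\frac{n+1}{3}.
$$
\end{proposition}

\begin{proof}
We use induction on $n$, and for fixed $n$ induction on $k$. Note that $n\ge3$. If $k=1$, then $Z\in|bL|$ for some $b\ge1$, and $\delta_Z(X,L)=b(n+1)$ by~\eqref{eq:S-divisor}. So we assume that $k\ge2$.

Suppose that $n>2k+1$. Choose $b$ such that $bL$ is very ample, and take a general $H\in|bL|$. Then $H$ is a smooth well formed weighted complete intersection of dimension $n-1$. A component $Z'$ of $Z\cap H$ has codimension $k<\frac{n-1}{2}$ in $H$. By induction one has $\delta_{Z'}(H,L|_H)\ge\frac n3$, and Lemma~\ref{lemma:AZ} gives
$$
\delta_Z(X,L)\ge\delta_{Z'}(X,L)\ge\frac{n+1}{3}.
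$$

Now suppose that $n=2k+1$ and that the assertion fails. Then there are a divisor $E$ whose center contains $Z$, and positive numbers $t_0$ and $\varepsilon$, such that
$$
\frac{A(E)}{S(E)}<t_0<\frac{n+1}{3(1+\varepsilon)}.
$$
For $m\gg0$ choose an $m$-basis type divisor $D$ with $\ord_ED=S_m(E)$. The log canonical threshold $t$ of $D$ at the generic point of $Z$ is then less than $t_0$. If $F$ is a divisor over $X$ whose center strictly contains $Z$, then Theorem~\ref{theorem:BJ} and the induction on $k$ give
$$
t\ord_FD\le t(1+\varepsilon)S(F)<\frac{n+1}{3}S(F)\le A(F).
$$
Hence $Z$ itself is a log canonical center of $(X,tD)$. By Lemma~\ref{lemma:center} one has
$$
t\ge k\ge\frac{2k+2}{3}=\frac{n+1}{3}>t_0,
$$
a contradiction.
\end{proof}

\section{Threshold bound}
\label{section:bound}

In this section we deduce Theorem~\ref{theorem:main} from Proposition~\ref{proposition:small} and the inequalities of Appendix~\ref{section:weights}. We say that an ideal sheaf $\JJ\subset\OO_X$ is \emph{generated in degrees at most $\ell$} if it is generated by sections of the sheaves $\JJ(j)$ with $j\le\ell$. The zero scheme of $\JJ$ is denoted by $V(\JJ)$.

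\begin{lemma}
\label{lemma:generation}
Let $D\sim_\QQ tL$ be an effective $\QQ$-divisor, and let $\JJ$ be its multiplier ideal. Suppose that $V(\JJ)$ is not empty. Then $\JJ$ is generated in degrees at most
$$
t-r+\sigma+\dim V(\JJ)+2.
$$
\end{lemma}

\begin{proof}
Put $Z=V(\JJ)$ and $P=\CC[x_0,\ldots,x_N]$, and let $\mm\subset P$ be the irrelevant ideal. Let $I\subset P$ be the preimage of the ideal $\bigoplus H^0(X,\JJ(\ell))$ of the ring~\eqref{eq:ring}. One has $H^0_\mm(P/I)=0$, while
$$
H^1_\mm(P/I)_\ell\cong H^1(X,\JJ(\ell)),\qquad
H^{i+1}_\mm(P/I)_\ell\cong H^i(Z,\OO_Z(\ell))\ \text{ for } i\ge1.
$$
The last group is zero for $i>\dim Z$, and embeds into $H^{i+1}(X,\JJ(\ell))$ for $1\le i\le\dim Z$. The Nadel vanishing theorem~\cite[Theorem~9.4.8]{La04} therefore shows that $H^i_\mm(P/I)_\ell=0$ for all $i$ and all $\ell>t-r$.

Consider the ring $P'=\CC[z_0,\ldots,z_N]$ with the standard grading and the irrelevant ideal $\mm'$. Embed $P$ into $P'$ by $x_i\mapsto z_i^{a_i}$. Then $P'$ is a free graded $P$-module with a basis in degrees at most $\sigma$, and $\mm'$ is the radical of $\mm P'$. Thus
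$$
H^i_{\mm'}(P'/IP')\cong H^i_\mm(P/I)\otimes_PP'.
$$
This module is zero for $i>\dim Z+1$, and for every $i$ it vanishes in degrees greater than $t-r+\sigma$. So the Castelnuovo--Mumford regularity of $P'/IP'$ is at most $t-r+\sigma+\dim Z+1$, and $IP'$ is generated in degrees at most $t-r+\sigma+\dim Z+2$. The same holds for $I$, because $IP'/\mm'IP'\cong I/\mm I$ by flatness.
\end{proof}

\begin{lemma}
\label{lemma:Bezout}
Let $\JJ\subset\OO_X$ be an ideal sheaf generated in degrees at most $\ell$, where $\ell>0$. Suppose that $V(\JJ)$ has codimension at least $k$, where $1\le k\le n$. Then for every prime divisor $E$ over $X$ one has
$$
\ord_E\JJ\le\frac{\ell\,\Pi^{1/k}}{k}\,A(E).
$$
\end{lemma}

\begin{proof}
We may assume that $\ord_E\JJ>0$ and that $\ell$ is a positive integer. Fix a point $p$ of the center of $E$, and a positive integer $q$ such that $|qL|$ has no base points. Consider the linear subsystem of $|q\ell L|$ spanned by the products $g^qh$, where $g$ is a section of $\JJ(j)$ with $j\le\ell$, and $h$ is a section of $\OO_X(q(\ell-j))$. Its base locus is the support of $V(\JJ)$. Hence $k$ general sections $g_1,\ldots,g_k$ from this system define a subscheme $Y\subset X$ of pure codimension $k$. It contains $p$, and $\ord_Eg_i\ge q\ord_E\JJ$ for all $i$.

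Let $T$ be a general smooth $k$-dimensional germ through $p$ in $X$, and let $\mathfrak{a}\subset\OO_{T,p}$ be the ideal generated by $g_1,\ldots,g_k$. Its multiplicity $e(\mathfrak{a})$ equals $\mult_pY$. The log canonical threshold does not increase under restriction to $T$, so that
$$
\operatorname{lct}(\mathfrak{a})\le\frac{A(E)}{q\ord_E\JJ}.
$$
The inequality $e(\mathfrak{a})\operatorname{lct}(\mathfrak{a})^k\ge k^k$ of~\cite{dFEM04} now yields
\begin{equation}
\label{eq:lower}
\mult_pY\ge\left(\frac{kq\ord_E\JJ}{A(E)}\right)^k.
\end{equation}

To bound the multiplicity from above, let $\widehat{Y}\subset\Aff^{N+1}$ be the affine cone over $Y$, and let $\widehat{p}=(p_0,\ldots,p_N)$ be a point of the punctured cone over $p$. The morphism
$$
\pi\colon\Aff^{N+1}\to\Aff^{N+1},\qquad x_i=z_i^{a_i}-1+p_i,
$$
sends $p'=(1,\ldots,1)$ to $\widehat{p}$ and is \'etale at $p'$. Therefore
$$
\mult_pY=\mult_{\widehat{p}}\widehat{Y}=\mult_{p'}\pi^{-1}(\widehat{Y}).
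$$
The scheme $\pi^{-1}(\widehat{Y})$ has codimension $c+k$ and is defined by $c+k$ polynomials whose usual degrees are at most $d_1,\ldots,d_c,q\ell,\ldots,q\ell$. By B\'ezout's theorem, $\mult_pY\le\Pi\cdot(q\ell)^k$. Comparing this with~\eqref{eq:lower} completes the proof.
\end{proof}

\begin{theorem}
\label{theorem:explicit}
Suppose that $X$ is Fano. Then
$$
\delta(X,L)\ge\frac{n+1}{3+\left(5+\frac{6\sigma+8}{n}\right)\Pi^{2/n}}.
$$
\end{theorem}

\begin{proof}
Fix a prime divisor $E$ over $X$ and a positive rational number $t<\frac{n+1}{3}$. For $m\gg0$ choose an $m$-basis type divisor $D$ with $\ord_ED=S_m(E)$, and let $\JJ$ be the multiplier ideal of $tD$. By the definition of a multiplier ideal,
\begin{equation}
\label{eq:order}
tS_m(E)<A(E)+\ord_E\JJ.
\end{equation}

By Theorem~\ref{theorem:BJ} and Proposition~\ref{proposition:small}, one has $t\ord_FD<A(F)$ for every divisor $F$ whose center has codimension less than $\frac n2$. So the codimension of $V(\JJ)$ is at least $k=\lceil\frac n2\rceil$. Since $r\ge1$, Lemma~\ref{lemma:generation} shows that $\JJ$ is generated in degrees at most
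$$
\ell=\frac{n+1}{3}+\sigma+\frac n2+1=\frac{5n+6\sigma+8}{6};
$$
this is also true if $\JJ=\OO_X$. Thus~\eqref{eq:order} and Lemma~\ref{lemma:Bezout} give
$$
tS_m(E)\le\left(1+\frac{2\ell}{n}\,\Pi^{2/n}\right)A(E).
$$
Now let $m$ tend to infinity, and then let $t$ tend to $\frac{n+1}{3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
By Remark~\ref{remark:linear} we may assume that the equations of $X$ have no linear terms. Since $r\ge1$, Proposition~\ref{proposition:weights} gives $\sigma\le2n$ and $\Pi^{2/n}\le16$. Hence the denominator in Theorem~\ref{theorem:explicit} does not exceed
$$
3+16\left(17+\frac8n\right)=275+\frac{128}{n},
$$
which is less than $300$ for $n\ge6$. It remains to recall that $\delta(X)=\frac1r\delta(X,L)$.
\end{proof}

\begin{remark}
For particular families Theorem~\ref{theorem:explicit} is much stronger than Theorem~\ref{theorem:main}. For instance, if all weights equal $1$, then $\sigma=0$ and $\Pi\le2^n$, so the constant $300$ can be replaced by $24$ for $n\ge33$.
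\end{remark}

\section{Families}
\label{section:families}

We will use two operations on families. First, by~\cite[Theorem~1.2]{PST17} every family has a weight equal to $1$, and a general divisor in $|\OO_X(1)|$ on its general member $X$ is smooth. So if the index and the dimension are at least $2$, deleting this weight gives a family whose dimension and index are smaller by $1$.

Second, one can add a weight equal to $1$. Indeed, let $x$ be the new variable, and take general equations of the same degrees. The punctured cone they define is smooth along $\{x=0\}$, because its section by this hyperplane is smooth. It is smooth elsewhere by Bertini's theorem, and $\CC^*$ acts on it freely. Both operations take free families to free families.

\begin{proof}[Proof of Corollary~\ref{corollary:families}]
In each dimension there are finitely many families; see~\cite{PS20} or Proposition~\ref{proposition:weights}. By Theorem~\ref{theorem:main}, a family of index $r$ and dimension at least $300r-1$ is K-stable. This proves assertion~(i).

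Let $F(n)$ be the number of families of dimension $n$, and let $F_0(n)$ be the number of free ones. Let $n$ be large, and put $j=\lfloor\frac{n+1}{300}\rfloor$. A family of dimension $n$ that is not K-stable has index greater than $j$. Deleting $j$ weights equal to $1$, we see that there are at most $F(n-j)$ such families, and at most $F_0(n-j)$ of them are free.

Take a free family of dimension $n-j$ and an integer $d$ with $\frac j2<d\le j$ that is not one of its weights. By Proposition~\ref{proposition:weights} the number of weights greater than $\frac j2$ is bounded by an absolute constant, so there are $\frac j2-O(1)$ choices of $d$. Add $j+1$ weights equal to $1$ and a general equation of degree $d$. By Bertini's theorem we obtain a free family of dimension $n$; it is Fano because $d\le j$. The original family is recovered from the new one and the number $d$. Again by Proposition~\ref{proposition:weights}, the number of degrees of the new family that exceed $\frac j2$ is bounded by an absolute constant. Therefore
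$$
\frac{F_0(n-j)}{F_0(n)}=O\left(\frac1n\right),
$$
which gives assertion~(ii).

Suppose that assertion~(iii) fails. Then there is a constant $C$ such that $F(n)\le CF(n-j)$ for all large $n$. Iterating this inequality $O(\log n)$ times, we find that $F(n)$ is bounded by a polynomial in $n$. But every partition $n=\sum(d_i-1)$ gives a family of usual complete intersections of dimension $n$ and index $1$, and the number of partitions grows faster than any polynomial. This contradiction proves assertion~(iii).
\end{proof}

\appendix

\section{Weights and degrees}
\label{section:weights}

Here we bound $\sigma$ and $\Pi$ in terms of the number
$$
e=n+1-r=\sum(d_j-1)-\sigma.
$$
We assume that the equations of $X$ have no linear terms; in particular, $d_j\ge2$ for all $j$. The next lemma refines~\cite[Lemma~3.1(iii)]{PS20}. The idea of comparing the weights that are at least $w$ with the degrees that are at least $2w$ appears in~\cite[\S3]{PS26}.

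\begin{lemma}
\label{lemma:logs}
For every real number $w\ge2$ one has
$$
\sum_{a_i\ge w}\log a_i\le\sum_{d_j\ge2w}\log d_j.
$$
\end{lemma}

\begin{proof}
Let $q>1$ be a power of a prime $p$, and let $\Lambda$ be the set of indices $i$ such that $a_i\ge w$ and $q$ divides $a_i$. The coordinate stratum of $\PP$ with coordinates $x_i$, $i\in\Lambda$, has dimension $|\Lambda|-1$ and does not meet $X$. So at least $|\Lambda|$ of the equations contain a monomial in these variables alone. Such a monomial has at least two factors, so its degree is at least $2w$; also, its degree is divisible by $q$. Thus
$$
\#\{i : a_i\ge w,\ q\mid a_i\}\le\#\{j : d_j\ge2w,\ q\mid d_j\}.
$$
Multiply this by $\log p$ and sum over all prime powers $q$.
\end{proof}

\begin{proposition}
\label{proposition:weights}
One has $\sigma\le2e$, $\sum(d_j-1)\le3e$, and $\Pi\le4^e$.
\end{proposition}

\begin{proof}
The function $\psi(x)=\frac{x-1}{\log x}$ is positive and increasing for $x\ge2$. Integrate the inequality of Lemma~\ref{lemma:logs} against $d\psi(w)$ over $w\ge2$, and add the inequality for $w=2$ multiplied by $\psi(2)$. This gives
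\begin{equation}
\label{eq:sigma}
\sigma=\sum_{a_i\ge2}\psi(a_i)\log a_i\le\sum_{d_j\ge4}\psi\left(\frac{d_j}{2}\right)\log d_j.
\end{equation}

We claim that $\psi(x)\log(2x)\le\frac23(2x-1)$ for $x\ge2$. This is equivalent to
$$
\frac{3(x-1)}{x+1}\le\log_2x.
$$
Both sides equal $1$ at $x=2$, and their derivatives satisfy $\frac{6}{(x+1)^2}\le\frac{1}{x\log2}$ for $x\ge2$. The claim follows, and~\eqref{eq:sigma} becomes
$$
\sigma\le\frac23\sum_{d_j\ge4}(d_j-1).
$$
Therefore
$$
e\ge\sum_{d_j\le3}(d_j-1)+\frac13\sum_{d_j\ge4}(d_j-1).
$$
This implies the first two inequalities of the proposition. The third one holds because $d\le4^{d-1}$ for $d\in\{2,3\}$, and $d\le4^{(d-1)/3}$ for $d\ge4$.
\end{proof}

\end{document}
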